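\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\sv}{\mathsf v}
\newcommand{\LE}{\operatorname{LE}}
\newcommand{\RLE}{\operatorname{RLE}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Cp}{\operatorname{cap}}
\newcommand{\Cb}{\overline{\operatorname{cap}}}

\title{Pinned Periodic Media at the Upper Critical Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the ground state of a harmonic interface pinned to a uniformly random substrate, for ferromagnetic elastic kernels at their upper critical dimension. These include the long range kernel $|k|$ in dimension two and short range elasticity in dimension four. We show that (1) the mean square displacement at distance $r$ is $\frac1{18}\log\log r+O(1)$, (2) the renormalized force correlator converges to the cusped fixed point of the functional renormalization group, and (3) avalanche sizes follow the law $S^{-3/2}e^{-S/4}$. The limits depend on neither the kernel nor the dimension. This confirms, for this model, predictions of Chitra, Giamarchi and Le Doussal and of Le Doussal and Wiese.
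\end{abstract}

\section{Introduction}

\subsection{Overview}
Charge density waves and vortex lattices are modelled as elastic media in a random environment that is periodic in the displacement. The main physical tool for such systems is the functional renormalization group (FRG) \cite{Fis86,GL95}. Its one-loop approximation is expected to be exact at the upper critical dimension. That dimension is four for short range elasticity, but it is two for the kernel $|k|$ produced by Coulomb interactions in a planar charge density wave.

There are three main predictions in the critical case. First, Chitra, Giamarchi and Le Doussal \cite{CGL99} predicted that the mean square displacement at distance $r$ grows like a universal constant times $\log\log r$, both in dimension four and for the kernel $|k|$ in dimension two. For period one, their FRG calculation gives the constant $1/18$ and their replica variational calculation gives $1/(2\pi^2)$. Second, the renormalized correlator of the pinning force should approach the fixed point $\frac1{36}-\frac16u(1-u)$, which has a cusp at the integers \cite[Section II.C]{CGL99}. Third, when the medium is pulled by a weak spring, its ground state moves by jumps called static avalanches. Le Doussal and Wiese \cite{LW09} predicted that their sizes follow the law $S^{-3/2}e^{-S/4S_*}$ for a suitable scale $S_*$.

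We prove all three statements for the discrete Gaussian surface on a disordered substrate (see \cite{TD90}), which is the strong pinning model of the periodic class. The constant is $1/18$. The only scaling assumption on the kernel is that the associated random walk has return probabilities of order $n^{-2}$. We work at zero temperature and with this one type of disorder. Universality in the disorder, which the physical arguments also assert, is not addressed.

The proof has three parts. We first solve the model in terms of a random spanning tree. The avalanches are the clusters of the tree, and the covariance of the heights is given by the law of the point where three branches meet. We then prove that the probability $q$ that three branches from nearby sites never meet obeys the one-loop equation $dq=-3q^2\,dI$, where $I$ is the bubble diagram. The device that separates scales is to erase the loops of a walk from both of its ends, so that no estimate on cut times is needed. Finally, a law of large numbers for the capacity of a branch gives the avalanche law.

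Rigorous bounds on height fluctuations for other kinds of disorder appear in \cite{DHP,DEHP,DEP}, and for long range chains in \cite{CDFL}. We know of no published proof of the predictions above. A link between \emph{driven} charge density waves, sandpiles and loop-erased walk is known in physics \cite{NM94,FLW08}, and our description of the static avalanches resembles the burning bijection \cite{MD92}. Voronoi cells of the cut and flow lattices of a graph are studied in \cite{BHN97,Ami10}, and the tiling of a zonotope by parallelepipeds goes back to Shephard \cite{She74}. De Jong and Shokrieh \cite{dJS} used spanning trees to compute the trace of the second moment of such a cell.

For simple random walk on $\Z^4$, the idea of a closed equation for a three-walk escape probability is due to Lawler \cite{Law95}. Sharp asymptotics were obtained by Lawler, Sun and Wu \cite{LSW19}; see also \cite{HS}. We do not use these results, which do not cover long range walks. Our last step follows the capacity approach to Aldous's line-breaking construction \cite{Ald91} developed in \cite{PR04,Sch09}.

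\subsection{Results}
Let $c$ be a symmetric probability distribution on $\Z^d$ whose support generates $\Z^d$, with $\sum_xc(x)|x|^\delta<\infty$ for some $\delta\in(0,1]$. We assume $c(0)\ge\frac12$, which only fixes the unit of energy. Put
\[
\omega(k)=\sum_xc(x)(1-\cos k\cdot x)\in[0,1],\qquad P_n(x)=\int(1-\omega(k))^n\cos(k\cdot x)\,dk,
\]
where $dk$ is the uniform probability measure on $[-\pi,\pi]^d$. Thus $P_n$ is the $n$-step law of the random walk with steps $c$. Throughout, we assume that the kernel is \emph{critical}:
\begin{equation}\label{crit}
P_n(0)\asymp n^{-2}.
\end{equation}
This holds for finite range kernels in $d=4$. It also holds for $c(x)\asymp|x|^{-3d/2}$ in $d=1,2,3$, where $\omega(k)\asymp|k|^{d/2}$, and for anisotropic kernels such as $\omega(k)\asymp k_1^2+k_2^2+|k_3|$ in $d=3$. Implied constants may depend on $c$.

Let $c_N$ be the projection of $c$ to the torus $\Z_N^d$. The \emph{substrate} is a family $(\eta_x)$ of independent uniform variables in $[0,1)$. For $\mu\in(0,1]$ and $u\in\mathbb R$, the \emph{ground state} $h^u$ minimizes
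\[
\frac12\sum_{\{x,y\}}c_N(x-y)(h_x-h_y)^2+\frac\mu2\sum_x(h_x-u)^2
\qquad\text{over } h_x\in\eta_x+\Z .
\]
It is almost surely unique for almost every $u$, and we take the right-continuous version in $u$. We write $h=h^0$ and $T=1/\mu$, and we always let $N\to\infty$ before $T\to\infty$.

\begin{theorem}\label{T1}
For $T\ge3$, $|x|\ge3$ and all sufficiently large $N$,
\[
\E(h_x-h_0)^2=\frac1{18}\log\log\min(|x|,T)+O(1),\qquad \E h_0^2=\frac1{36}\log\log T+O(1).
\]
The error terms are bounded uniformly in $x$ and $T$.
\end{theorem}

The \emph{bubble diagram} and the \emph{renormalized force correlator} are
\[
I(T)=\int\frac{dk}{(\omega(k)+\mu)^2}\asymp\log T,\qquad
\Delta_T(u)=\lim_{N\to\infty}\frac{\mu^2}{N^d}\operatorname{Cov}\Big(\sum_xh^u_x,\sum_xh^0_x\Big).
\]

\begin{theorem}\label{T2}
Uniformly in $u\in[0,1]$, as $T\to\infty$,
\[
I(T)\Delta_T(u)=\frac1{36}-\frac{u(1-u)}6+O\Big(\sqrt{\frac{\log\log T}{\log T}}\Big).
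\]
\end{theorem}

We will see that as $u$ runs through a period, every site jumps exactly once, by one unit. An \emph{avalanche} is the set of sites that jump at a given value of $u$. Let $S_0$ be the avalanche containing the origin, and put $S_*=T^2/(6I(T))$.

\begin{theorem}\label{T3}
For every integer $r\ge1$,
\[
\lim_{T\to\infty}\lim_{N\to\infty}\E\big(|S_0|/S_*\big)^r=\int_0^\infty t^r\,\frac{t^{-1/2}e^{-t/4}}{2\sqrt\pi}\,dt .
\]
Consequently, for $0<a<b<\infty$ and $N$ growing fast enough with $T$, the expected number of avalanches per site and per period with size in $[aS_*,bS_*]$ is asymptotic to
\[
\frac1{S_*}\int_a^b\frac{t^{-3/2}e^{-t/4}}{2\sqrt\pi}\,dt .
\]
\end{theorem}

Section~\ref{S2} collects facts about spanning trees and random walks. Section~\ref{S3} contains the exact solution. Section~\ref{S4} derives the one-loop equation and proves Theorems~\ref{T1} and~\ref{T2}, and Section~\ref{S5} proves Theorem~\ref{T3}.

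\section{Preliminaries}\label{S2}

\subsection{Spanning trees and loop-erasure}
Join distinct sites $x,y\in\Z_N^d$ by an edge of conductance $c_N(x-y)$ whenever this is positive. Join every site to a root $\partial$ by a \emph{root edge} of conductance $\mu$. All conductances $c_e$ are at most $1$. Functions vanish at $\partial$, and $df(x,y)=f_x-f_y$. A \emph{flow} $J$ is an antisymmetric function on oriented edges, and $\dv J(x)=\sum_yc_{xy}J(x,y)$. Then
\[
\langle\dv J,f\rangle=\sum_ec_eJ(e)\,df(e),
\]
and the operator $L=\dv d$ has symbol $\omega+\mu$.

Let $\cT$ be a random spanning tree with law $\prod_{e\in\cT}c_e/\det L$. Its \emph{clusters} are the components of $\cT\setminus\partial$. Let $M(x)$ be the probability that $0$ and $x$ lie in the same cluster. Then $\hat M\ge0$, and $\chi=\hat M(0)$ is the mean size of the cluster of $0$.

All walks have step law $c$. A \emph{killed walk} is $X[0,\xi]$, where the lifetime $\xi$ is independent of $X$ and $\PP(\xi\ge j)=(1+\mu)^{-j}$. The loop-erasure of $X[0,t]$ is $\LE X[0,t]=(X_{\sigma_l})$, with \emph{skeleton times}
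\[
\sigma_0=0,\qquad\sigma_{l+1}=1+\max\{j\le t:X_j=X_{\sigma_l}\}.
\]
The reverse erasure $\RLE$ is defined in the same way, starting from the other end.

Wilson's algorithm \cite{Wil96} builds the branches of $\cT$ from given sites one at a time. It runs a killed walk from the next site, stops it if it hits the previous branches, and adds its loop-erasure. A walk that is killed is joined to $\partial$.

The same recipe makes sense on $\Z^d$ and gives the limit $N\to\infty$. Indeed, given the lifetimes and increments of finitely many walks, the number of starting points for which they all join the cluster of $0$ is at most polynomial in the lifetimes, and it is independent of $N$ for large $N$. By dominated convergence, $\hat M$ converges uniformly and all moments of the cluster size converge.

We use two published facts.
\begin{itemize}
\item[(A)] For independent killed walks $X,Y$ with arbitrary starting points,
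$\PP(\LE X\cap Y\ne\emptyset)\ge2^{-8}\,\PP(X\cap Y\ne\emptyset)$ \cite[Lemma 1.2 and the remark after it]{LPS03}.
\item[(B)] Given the starting point of a finite walk and the multiset of oriented edges it traverses, its loop-erasure and its reverse erasure have the same law \cite[Lemma 7.2.1]{Law91}.
\end{itemize}
Fact (B) holds on any graph. With one formal variable per oriented edge, the generating function of the paths with erasure $\gamma$ is, for either erasure, the weight of $\gamma$ times the principal minor of the Green matrix on $\gamma$.

Let $\sigma$ be the first skeleton time of $X[0,t]$ that is at least $n$. The \emph{mixed erasure at time $n$} consists of the points $X_{\sigma_l}$ with $\sigma_l<n$, followed by $\RLE X[\sigma,t]$. If $\sigma$ does not exist, it is the usual erasure.

\begin{lem}\label{mixed}
The mixed erasure and the usual erasure have the same law jointly with the range of the walk.
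\end{lem}
\begin{proof}
Given $\sigma$ and $X[0,\sigma]$, the path $X[\sigma,t]$ is a walk conditioned to avoid the earlier skeleton points. This condition depends only on its range, so (B) applies to it.
\end{proof}

\subsection{Random walk estimates}
We have $P_n(x)\le P_n(0)$. The quantity $\int\omega(1-\omega)^n=P_n(0)-P_{n+1}(0)$ decreases in $n$, so \eqref{crit} gives
\begin{equation}\label{grad}
\int\omega(1-\omega)^n\le Cn^{-3}.
\end{equation}
We will also use
\begin{equation}\label{expand}
\frac1{(\omega+\mu)^2}=\sum_{j\ge0}\frac{(j+1)(1-\omega)^j}{(1+\mu)^{j+2}},\qquad
I(T)=\sum_{j\le T}(j+1)P_j(0)+O(1).
\end{equation}
Suppose that $Y=X$, or that $Y$ is independent of $X$. Summing \eqref{crit} over pairs of times gives
\begin{equation}\label{long}
\PP\big(X[0,n]\cap Y[n',\infty)\ne\emptyset\big)\le Cn/n'\qquad(n'\ge2n\ge2).
\end{equation}

Put $\psi_m(x)=1-P_m(x)/P_m(0)\in[0,1]$ and $\psi_m(\partial)=1$.

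\begin{lem}\label{maxi}
For a walk from $0$, all $m,n\ge1$ and all $x$,
\[
\E\max_{t\le n}\psi_m(X_t)\le C(n/m)^{1/2},\qquad
\E\sup_{t\ge n}P_m(X_t+x)\le CP_m(0)\,(m/n)^{1/3}.
\]
\end{lem}
\begin{proof}
By \eqref{grad}, $|P_{m+j}(y)-P_m(y)|\le CjP_m(0)/m$ for all $y$. Hence $\psi_m(X_t)+Ct/m$ is a submartingale with mean at most $2Ct/m$. Doob's inequality bounds the first expectation by $\epsilon+Cn/(\epsilon m)$ for any $\epsilon>0$.

For the second, suppose that $P_m(X_t+x)\ge\epsilon P_m(0)$ at a first time $t\ge n$. The conditional mean of $P_m(X_{t+j}+x)$ is then at least $\epsilon P_m(0)/2$ for $0\le j\le\epsilon m/(2C)$. On the other hand, $\sum_{t\ge n}\E P_m(X_t+x)\le C/n$. So such a time exists with probability at most $Cm/(\epsilon^2n)$. Optimize over $\epsilon$ in both bounds.
\end{proof}

\section{Solving the model}\label{S3}

\subsection{The ground state as a flow}
Number and orient the edges, and let $\lambda$ be the flow equal to $3^{-i}$ on the $i$th edge. Orient every cycle so that the sum of $\lambda$ along it is positive. Let $F$ be a spanning tree of a connected subgraph $H$. An \emph{$F$-flow} on $H$ is a flow with $|J|<\frac12$ on $F$, and with $J(e)=\frac12$ on every other edge of $H$, oriented along its fundamental cycle. In a \emph{random} $F$-flow, the values on $F$ are independent and uniform.

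\emph{An $F$-flow, and hence $F$ itself, is determined by its divergence.} To see this, let $|J'|\le\frac12$ have the same divergence as $J$. Then $c(J'-J)$ is a combination of the oriented fundamental cycles with nonpositive coefficients. So $J$ is the unique maximizer of $\sum_e\lambda(e)c_eJ'(e)$ among such flows.

Put $\phi^u=h^u-u$ and $\rho(t)=\frac12-\{t\}$, where $\{t\}$ is the fractional part.

\begin{prop}\label{flow}
\begin{enumerate}
\item[(i)] $\phi^0$ has the law of $L^{-1}\dv J$, where $J$ is a random $\cT$-flow.
\item[(ii)] The process $(\phi^u)_u$ can be coupled with $\cT$ so that
\[
\phi^u=\bar\phi+\sum_S\rho(u-u_S)\mathbf 1_S,\qquad\sum_x\bar\phi_x=0.
\]
Here $S$ runs over the clusters, the $u_S$ are independent and uniform in $[0,1)$ given $\cT$, and $\bar\phi$ does not depend on $u$. In particular, the avalanches are the clusters.
\end{enumerate}
\end{prop}
\begin{proof}
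Let $\mathcal V$ be the Voronoi cell of the lattice of integer-valued functions for the quadratic form $\langle f,Lf\rangle$. It has volume $1$, and $\phi^u$ is the point of $\mathcal V$ congruent to $\eta-u$. So $\phi^0$ is uniform on $\mathcal V$. If $Lf=\dv J$ with $|J|\le\frac12$, then $f\in\mathcal V$, because for integer-valued $n$,
\[
2\langle Lf,n\rangle\le\sum_ec_e|dn(e)|\le\langle n,Ln\rangle .
\]

(i) For a fixed tree, the map from the values of $J$ on the tree to $f=L^{-1}\dv J$ is affine. Its Jacobian is $\prod c_e/\det L$, the probability of that tree. Different trees have disjoint images. Hence $f$ has a density at most $1$ supported on $\mathcal V$, so it is uniform on $\mathcal V$.

(ii) Define a flow $\bar J$ as follows. It vanishes on root edges. On the subgraph induced by a cluster $S$, it is a random flow for the tree $\cT\cap S$. On an edge from $S$ to another cluster $S'$, it equals $\rho(u_S-u_{S'})$. Put $\bar\phi=L^{-1}\dv\bar J$. Then $\mu\sum_x\bar\phi_x=\langle\dv\bar J,1\rangle=0$.

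Let $f^u=\bar\phi+\sum_S\rho(u-u_S)\mathbf 1_S$. Then $Lf^u=\dv J^u$, where $J^u$ equals $\bar J$ inside clusters, $\rho(u-u_S)$ on the root edges out of $S$, and
\[
\rho(u_S-u_{S'})+\rho(u-u_S)-\rho(u-u_{S'})\in\{-\tfrac12,\tfrac12\}
\]
on edges from $S$ to $S'$. Thus $f^u\in\mathcal V$ for all $u$. Also $f^u$ is congruent to $f^0-u$. It remains to show that $f^0$ is uniform on $\mathcal V$.

Fix the forest $F=\cT\setminus\partial$ and the order of the $u_S$. The map from the $u_S$ and the values of $\bar J$ on $F$ to $f^0$ is affine, with Jacobian
\[
\prod_{e\in F}c_e\prod_S\mu|S|\Big/\det L .
\]
This is the probability of $F$. Off a null set, $f^0$ determines $f^u$ for almost every $u$. It therefore determines the clusters and the $u_S$, then the divergence of the flow inside each cluster, and then $F$ and that flow. So $f^0$ again has density at most $1$ on $\mathcal V$.
\end{proof}

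\subsection{A formula for the covariance}
Let $y,z$ be independent with law $c$, and independent of $\cT$. Let $\sv$ be the \emph{median} of $0,y,z$ in $\cT$, the unique vertex lying on all three paths between them. With the convention $\cos(k\cdot\partial)=0$, put
\[
W(k)=\E[1-\cos k\cdot\sv],\qquad q_T=W(0)=\PP(\sv=\partial).
\]
Thus $q_T$ is the probability that $0,y,z$ lie in three different clusters. Let $D(x)=\E h_0h_x$.

\begin{prop}\label{cov}
With absolute implied constants,
\begin{gather}
(\omega+\mu)^2\hat D=\tfrac1{12}W+O(\omega+\mu),\label{Dhat}\\
q_T-O(\omega+\mu)\le(\omega+\mu)^2\hat M\le W+O(\omega+\mu).\label{Mhat}
\end{gather}
In particular, $\chi=T^2q_T+O(T)$.
\end{prop}
\begin{proof}
Consider a subgraph $B$ made of a spanning tree and two more edges, and give it weight $w(B)=\prod_{e\in B}c_e/\det L$. Either its cycles are two edge-disjoint cycles, or they form three internally disjoint paths $\pi_1,\pi_2,\pi_3$ between two branch points $a,b$. In the second case we call $B$ a \emph{theta graph}.

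Fix a real function $f$, and expand $\E\langle Lh,f\rangle^2=\E\big(\sum_ec_eJ(e)df(e)\big)^2$. The diagonal terms are $O(\langle f,Lf\rangle)$. Off-diagonal terms containing an edge of $\cT$ have mean zero. Group the remaining terms $(e,e')$ according to $B=\cT+e+e'$.

If $B$ has two edge-disjoint cycles, then $e$ and $e'$ run independently over them, and the sum vanishes because $df$ sums to zero along a cycle. If $B$ is a theta graph, then $e\in\pi_i$, $e'\in\pi_j$ and $\pi_l\subset\cT$, with $\{i,j,l\}=\{1,2,3\}$. Orient the paths from $a$ to $b$. Then $J(e)=\pm\frac12$ according to the sign of $\lambda(\pi_i)-\lambda(\pi_l)$, and similarly for $e'$. The product of the two signs is negative for exactly one of the three choices of $l$. Since $df$ sums to $f_a-f_b$ along each path, and the pairs $(e,e')$ are ordered,
\begin{equation}\label{th1}
\E\langle Lh,f\rangle^2=\frac12\sum_{B\text{ theta}}w(B)(f_a-f_b)^2+O(\langle f,Lf\rangle).
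\end{equation}

Next, $\langle\mathbf 1_S,Lf\rangle$ is the sum of $c_edf(e)$ over the edges leaving a cluster $S$. Exactly one of these edges, say $g=(x,\partial)$, belongs to $\cT$. Expand $\E\sum_S\langle\mathbf 1_S,Lf\rangle^2$ over pairs $(e,e')$. There are three kinds of terms.
\begin{itemize}
\item The terms $e=e'$ are $O(\langle f,Lf\rangle)$.
\item If $e=g\ne e'$, then $\cT+e'$ has one cycle, which contains $g$. For a fixed such subgraph, the sum of $df(e')$ along the cycle is $f_x$. These subgraphs have total weight $\mu\PP(g\notin\cT)\le\mu$. So these terms, and the symmetric ones, are $O(\mu^2\sum_xf_x^2)$.
\item If $g,e,e'$ are distinct, then $\cT+e+e'$ is a theta graph with one of these edges on each path. For a fixed theta graph and a fixed root edge $g$ on its paths, the sum over $(e,e')$ is $2(f_a-f_b)^2$.
\end{itemize}
Let $\nu(B)$ be the number of root edges on the three paths. It is at most $3$, and it equals $3$ when $\partial$ is a branch point. We have shown that
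\begin{equation}\label{th2}
\E\sum_S\langle\mathbf 1_S,Lf\rangle^2=2\sum_{B\text{ theta}}\nu(B)w(B)(f_a-f_b)^2+O(\langle f,Lf\rangle).
\end{equation}

Apply \eqref{th1} and \eqref{th2} to the real and imaginary parts of $f_x=e^{ik\cdot x}$, add, and divide by $N^d$. The left sides become $(\omega+\mu)^2\hat D$ and $(\omega+\mu)^2\hat M$. The sum of $w(B)|f_a-f_b|^2$ becomes $\sum_bw(0,b)(1-\cos k\cdot b)$, where $w(0,b)$ is the total weight of the theta graphs with branch points $0$ and $b$.

There are six ways to remove an ordered pair of the three path edges at $0$. Hence, for $b\ne0$,
\[
6w(0,b)=\sum_{y\ne z}c_{0y}c_{0z}\,\PP\big(\{0,y\},\{0,z\}\notin\cT,\ \text{the median of }0,y,z\text{ is }b\big),
\]
where $y$ and $z$ run over the neighbours of $0$, including $\partial$. This differs from $\PP(\sv=b)$ in two ways. Pairs containing $\partial$ have total weight $O(\mu)$. If $y=z$, or if one of the two edges is in $\cT$, then the median is $0$, $y$ or $z$. Therefore
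\[
6\sum_bw(0,b)(1-\cos k\cdot b)=W+O(\omega+\mu),\qquad6w(0,\partial)=q_T+O(\mu),
\]
and the proposition follows.
\end{proof}

From now on $M$, $\chi$, $\sv$, $W$ and $q_T$ denote the limits on $\Z^d$. They still satisfy \eqref{Mhat}.

\section{Computing the escape probability}\label{S4}

\subsection{A priori bounds}

\begin{lem}\label{apriori}
For large $T$, we have $q_T\asymp1/\log T$ and $\chi\asymp T^2/\log T$. For independent walks $X,Y$ with arbitrary starting points and $2\le n\le n'$,
\begin{gather}
\sum_x\PP\big(X[0,n]\cap(x+Y[0,n])\ne\emptyset\big)\le Cn^2/\log n,\label{saus}\\
\PP\big(X[0,n']\cap Y[n,\infty)\ne\emptyset\big)\le C\,\frac{1+\log(n'/n)}{\log n}.\label{window}
\end{gather}
\end{lem}
\begin{proof}
Since $\int\hat M=1$ and $\int\omega^{-1}<\infty$, the lower bound in \eqref{Mhat} gives $q_TI(T)\le C$.

For the opposite bound, let $\mathcal N_x$ count the pairs of times at which killed walks from $0$ and $x$ coincide. Their Green function $g=\sum_j(1+\mu)^{-j}P_j$ satisfies $\sum g=T+1$ and $\sum g^2\le4I(T)$. Thus $\sum_x\E\mathcal N_x=(T+1)^2$, and
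\[
\sum_x\E\mathcal N_x^2\le\sum_{x,a,b}\big(g(a)+g(b)\big)\big(g(a-x)+g(b-x)\big)g(a-b)^2\le16(T+1)^2I(T).
\]
By (A) and the Cauchy--Schwarz inequality,
\[
\chi\ge2^{-8}\sum_x\PP(\mathcal N_x>0)\ge2^{-12}\,T^2/I(T).
\]
Together with $\chi=T^2q_T+O(T)$, this proves the first assertions. The first inequality in the last display, with $T=n$, also gives \eqref{saus}.

For \eqref{window}, use the time blocks $B_0=[0,n]$ and $B_i=[2^{i-1}n,2^in]$. Let $j\ge1$, and let $l'\le l$ be the numbers $i,j$ in increasing order. The difference between the starting positions of $X(B_i)$ and $Y(B_j)$ is independent of their increments, and its law is bounded by $C(2^ln)^{-2}$. Cut the longer block into $2^{l-l'}$ pieces and apply \eqref{saus}. This gives
\[
\PP\big(X(B_i)\cap Y(B_j)\ne\emptyset\big)\le C2^{-|i-j|}/\log n .
\]
Now sum over $j\ge1$ and $i\le1+\log_2(n'/n)$.
\end{proof}

\subsection{Separating scales}
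Let $X^1,X^2,X^3$ be walks from $0,y,z$, with lifetimes $\xi_i$, and let $\gamma^i=\LE X^i[0,\xi_i]$. By Wilson's algorithm, $q_T$ is the probability of
\[
E_T=\big\{X^2[0,\xi_2]\cap\gamma^1=\emptyset,\ X^3[0,\xi_3]\cap(\gamma^1\cup\gamma^2)=\emptyset\big\}.
\]
The walks are transient, so we may define $\Gamma^i=\LE X^i[0,\infty)$ and
\[
A_n=\big\{X^2[0,n]\cap\Gamma^1=\emptyset,\ X^3[0,n]\cap(\Gamma^1\cup\Gamma^2)=\emptyset\big\},\qquad p(n)=\PP(A_n).
\]
The function $p$ is nonincreasing. Times are rounded down where necessary.

Given a large $n$, put
\[
s=\log n,\qquad\Lambda=\lceil s^{20}\rceil,\qquad n_j=n\Lambda^j,\qquad R_j=\bigcup_iX^i[0,n_j].
\]
Call a probability \emph{negligible} if it is $O(s^{-5})$. By \eqref{long}, outside a negligible event no walk visits $R_j$ at or after time $n_{j+1}$, for any $|j|\le8$. We assume this whenever we compare events.

Under this assumption, the skeleton times of $X^i[0,t]$ below $n_{j+1}$ are the same for all $t\ge n_{j+2}$. Only these times can give points of $R_j$. Hence
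\begin{equation}\label{stable}
\LE X^i[0,t]\cap R_j=\Gamma^i\cap R_j\qquad(t\ge n_{j+2}).
\end{equation}
In particular, up to a negligible event, $A_{n_j}$ is determined by the walks up to time $n_{j+2}$.

Let $\mathcal I(n,n')$ be the event that $X^i[0,n']$ meets $X^{i'}[n,\infty)$ for some $i\ne i'$.

\begin{lem}\label{slow}
We have $p(n)\asymp1/s$. For $n\le n'\le n^2$,
\begin{equation}\label{slow1}
0\le p(n)-p(n')\le\PP\big(A_n\cap\mathcal I(n,n')\big)\le C\,\frac{1+\log(n'/n)}{s^2}.
\end{equation}
Moreover, $q_T=p(T)+O(\log\log T/\log^2T)$.
\end{lem}
\begin{proof}
The inclusion $A_n\setminus A_{n'}\subset\mathcal I(n,n')$ is immediate from the definitions. The event $A_n$ is contained in $A_{n_{-3}}$, which is determined at time $n_{-1}$. An intersection in $\mathcal I(n,n')$ does not involve $R_{-1}$. The Markov property at time $n_{-1}$ and \eqref{window} therefore give
\begin{equation}\label{crude}
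\PP\big(A_n\cap\mathcal I(n,n')\big)\le Cp(n_{-3})\,\frac{1+\log(n'/n)}s+O(s^{-5}).
\end{equation}
If $n_3\le T\le n_4$, the lifetimes lie in $[n_2,n_5]$ outside a negligible event. By \eqref{stable} we then have $A_n\setminus\mathcal I(n,n_5)\subset E_T\subset A_n$. Thus
\[
q_T-O(s^{-5})\le p(n)\le q_T+Cp(n_{-3})\frac{\log s}s+O(s^{-5}).
\]
Recall that $q_T\asymp1/s$. The left inequality gives the lower bound on $p$. The right one, with $p\le1$, gives $p(n)\le C\log s/s$. Applying it again gives $p(n)\le C/s$. Now \eqref{crude} yields \eqref{slow1}, and the last display yields the estimate for $q_T$.
\end{proof}

Note that $\int W(1-\omega)^m=P_m(0)\,\E\psi_m(\sv)$. The next lemma evaluates this quantity.

\begin{lem}\label{median}
If $n=\min(m,T)$ is large, then $\E\psi_m(\sv)=p(n)+O(\log s/s^2)$.
\end{lem}
\begin{proof}
In Wilson's algorithm, let $t_2$ be the time at which $X^2$ hits $\gamma^1$ or is killed, and let $\beta=\LE X^2[0,t_2]$. Let $t_3$ be the time at which $X^3$ hits $\gamma^1\cup\beta$ or is killed. The median is one of $\partial$, $X^2_{t_2}$, $X^3_{t_3}$. We may assume that the lifetimes are at least $n_{-1}$.

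Suppose that $A_{n_{-4}}$ fails. If $t_2<n_{-2}$, the tree path between $0$ and $y$ lies in $R_{-1}$. Otherwise \eqref{stable} applies to both $\gamma^1$ and $\beta$ on $R_{-4}$, and it forces $t_3\le n_{-4}$. Then the tree path from $z$ to one of $0,y$ lies in $R_{-3}$. In both cases $\sv\in R_{-1}$. By the first bound of Lemma~\ref{maxi},
\[
\E\psi_m(\sv)\le p(n_{-4})+O(s^{-5}).
\]

For the lower bound, suppose first that $T\ge n_6$, so that $n=m$. We may assume that the lifetimes are at least $n_5$. On $A_{n_3}$, equation \eqref{stable} gives $t_2>n_3$, and then $t_3>n_1$. So $\sv$ is $\partial$ or is visited after time $n_1$. The second bound of Lemma~\ref{maxi} gives $\E\psi_m(\sv)\ge p(n_3)-O(s^{-5})$. If instead $T<n_6$, we use $\E\psi_m(\sv)\ge q_T$. In all cases Lemma~\ref{slow} finishes the proof.
\end{proof}

\subsection{The one-loop equation}

\begin{prop}\label{ode}
Let $n_7\le T\le n^2$ and $K=\log(T/n)$. Then
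\[
p(T)=p(n)-3p(n)^2\big(I(T)-I(n)\big)+O\Big(\frac{\log s}{s^2}+\frac{K^2}{s^3}\Big).
\]
\end{prop}
\begin{proof}
We may assume that the lifetimes are at least $n_6$.

\emph{Step 1: splitting the event.} Let $\tilde\gamma^i$ be the mixed erasure of $X^i[0,\xi_i]$ at time $n_3$. Define $\tilde E$ like $E_T$, with $\tilde\gamma^i$ in place of $\gamma^i$. By Lemma~\ref{mixed}, $\PP(\tilde E)=q_T$. Put $Y^i=X^i[n_4,\xi_i]$, and let $B$ be the event that $Y^{i'}$ meets $\RLE Y^i$ for some $i<i'$.

The mixed erasure switches direction at a time in $[n_3,n_4]$. Points visited after time $n_5$ are not visited by time $n_4$, so the reverse skeleton times beyond $n_5$ do not depend on the switching time. Together with \eqref{stable}, this gives
\[
\tilde\gamma^i\cap R_0=\Gamma^i\cap R_0,\qquad
\tilde\gamma^i\setminus X^i[0,n_5]=\RLE Y^i\setminus X^i[0,n_5].
\]
The first identity shows that $\tilde E\subset A_n$. Outside $\mathcal I(n,n_5)$, a point common to two different walks is visited by them either only before time $n$ or only after time $n_5$. So $\tilde E$ and $A_n\setminus B$ coincide outside $\mathcal I(n,n_5)$. By \eqref{slow1},
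\begin{equation}\label{split}
q_T=\PP(A_n\setminus B)+O(\log s/s^2).
\end{equation}

\emph{Step 2: reduction to pairs.} Up to a negligible error, $A_n$ belongs to the $\sigma$-field $\mathcal F$ generated by the walks up to time $n_2$. Given that $\xi_i\ge n_4$, the $Y^i$ are independent killed walks from the points $y_i=X^i_{n_4}$. By (B) and Wilson's algorithm, the conditional probability of $B$ given the $y_i$ is the probability that some two of them share a cluster. This equals
\[
\sum_{i<i'}M(y_i-y_{i'})-2\,\PP(y_1,y_2,y_3\text{ share a cluster}).
\]

For all three to share a cluster, one of the walks $Y^i$ must meet both of the others. Given $\mathcal F$, \eqref{window} shows that it meets a specified one with probability at most $CK/s$. At the first such time, apply the strong Markov property and use \eqref{window} again for the third walk. The triple term therefore has conditional mean $O(K^2/s^2)$.

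With $n^*=2(n_4-n_2)$, we have
\[
\E[M(y_i-y_{i'})\mid\mathcal F]=\int\hat M\,(1-\omega)^{n^*}\cos k\cdot(X^i_{n_2}-X^{i'}_{n_2})\,dk .
\]
Replacing the cosine by $1$ causes an error whose mean absolute value is at most
\[
(2n_2+2)\int\hat M\,\omega(1-\omega)^{n^*}\le Cn_2/n^*,
\]
because $\hat M\ge0$ and $\int\hat M=1$. This is negligible. So \eqref{split} becomes
\begin{equation}\label{pair}
q_T=p(n)\big(1-3\Pi+O(K^2/s^2)\big)+O(\log s/s^2),\qquad\Pi=\int\hat M\,(1-\omega)^{n^*}.
\end{equation}

\emph{Step 3: the pair probability.} Insert \eqref{Mhat} into $\Pi$ and expand with \eqref{expand}. The error terms of \eqref{Mhat} contribute $O(1/n^*)$. By Lemmas~\ref{slow} and~\ref{median},
\[
q_T\ge p(n)-O(K/s^2),\qquad\E\psi_{j+n^*}(\sv)\le p(n)+O(\log s/s^2)\quad(j\ge0).
\]
Hence
\[
\Pi=\big(p(n)+O(K/s^2)\big)\sum_{j\ge0}\frac{(j+1)P_{j+n^*}(0)}{(1+\mu)^{j+2}}+O(1/n^*).
\]
By \eqref{crit} and \eqref{grad}, the sum equals
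\[
\sum_{n^*<j\le T}(j+1)P_j(0)+O(1)=I(T)-I(n)+O(\log s),
\]
which is $O(K)$. Substitute this into \eqref{pair}, and replace $q_T$ by $p(T)$ using Lemma~\ref{slow}.
\end{proof}

Take $K=\sqrt{s\log s}$. Since $p(n)\asymp1/s$ and $I(T)-I(n)=O(K)$, the proposition gives
\[
\frac1{p(T)}-\frac1{p(n)}=3\big(I(T)-I(n)\big)+O(\log s).
\]
Iterate this from a fixed large scale. The error per unit increase of $s$ is $O(\sqrt{\log s/s})$. Summing, and using monotonicity between consecutive scales, we obtain
\begin{equation}\label{solved}
\frac1{p(n)}=3I(n)+O\big(\sqrt{\log n\,\log\log n}\big).
\end{equation}

\subsection{Completing the proofs of Theorems \ref{T1} and \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T2}]
By Proposition~\ref{flow}(ii), $\sum_x\phi^u_x=\sum_S|S|\,\rho(u-u_S)$. Therefore
\[
\Delta_T(u)=\mu^2\chi\int_0^1\rho(t)\rho(t+u)\,dt=\big(q_T+O(\mu)\big)\Big(\frac1{12}-\frac{u(1-u)}2\Big).
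\]
Now apply Lemma~\ref{slow} and \eqref{solved}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For large $m\le T$, Lemma~\ref{median} and \eqref{solved} give
\[
\E\psi_m(\sv)=\frac1{3I(m)}+O\Big(\frac{\sqrt{\log\log m}}{(\log m)^{3/2}}\Big).
\]
The error is summable against $1/m$. By \eqref{expand}, it follows that
\begin{equation}\label{Sigma}
\sum_{m\le n}(m+1)P_m(0)\,\E\psi_m(\sv)=\frac13\log\log n+O(1)\qquad(3\le n\le T).
\end{equation}

Invert the Fourier transform in \eqref{Dhat} and let $N\to\infty$. The error term contributes $O(\int\omega^{-1})=O(1)$. Expand with \eqref{expand}. By \eqref{crit}, replacing the factor $(1+\mu)^{-m-2}$ by $\mathbf 1_{m\le T}$ costs $O(1)$. Then \eqref{Sigma} gives $\E h_0^2=\frac1{36}\log\log T+O(1)$.

In the same way,
\[
\E(h_x-h_0)^2=\frac16\sum_{m\le T}(m+1)V_m+O(1),\qquad V_m=\int W(1-\omega)^m(1-\cos k\cdot x)\,dk .
\]
Since the support of $c$ generates $\Z^d$, we have $1-\cos k\cdot x\le C|x|^2\omega(k)$. By \eqref{grad}, the terms with $m>|x|^3$ contribute $O(1)$. The terms with $|x|^{\delta/8}<m\le|x|^3$ also contribute $O(1)$, because $0\le V_m\le2P_m(0)\E\psi_m(\sv)\le C/(m^2\log m)$.

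For $1\le m\le|x|^{\delta/8}$, write
\[
V_m=P_m(0)\,\E\psi_m(\sv)-P_m(x)+\tfrac12\E\big[P_m(\sv+x)+P_m(\sv-x);\ \sv\ne\partial\big].
\]
Put $n=|x|^{\delta/2}$. By the moment assumption, the three walks stay within distance $|x|/2$ of the origin up to time $n$, except with probability $O(|x|^{-\delta/2})$. For the same reason, $P_m(x')=O(|x|^{-\delta/2})$ when $|x'|\ge|x|/2$. If $\sv$ is visited after time $n$, we use the second bound of Lemma~\ref{maxi}. The last two terms of $V_m$ are therefore
\[
O\big(|x|^{-\delta/2}+m^{-2}(m/n)^{1/3}\big),
\]
and their total contribution is $O(1)$. The main terms are summed by \eqref{Sigma}, up to $\min(T,|x|^{\delta/8})$. This gives the result.
\end{proof}

\section{Computing the avalanche law}\label{S5}

In this section $T\to\infty$, and
\[
s=\log T,\qquad\kappa=\chi/T\asymp T/s,\qquad\ell=\lceil T/s^3\rceil,\qquad m=\lceil T/\sqrt s\,\rceil .
\]
Thus $\ell\ll\kappa\ll m\ll T$.

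\subsection{The capacity of a branch}
For a finite set $A$, put $\Cp_j(A)=\sum_{a\in A}\PP_a(X_1,\dots,X_j\notin A)$ and $\Cp=\Cp_\infty$. By time reversal, $\Cp_j(A)$ is the sum over $x$ of the probability that a walk from $x$ first hits $A$ at time $j$. Define
\[
Z(A)=\sum_{j\ge0}\frac{\Cp_j(A)}{(1+\mu)^j}=\sum_x\PP_x\big(X[0,\xi]\cap A\ne\emptyset\big),\qquad
\Cb(A)=\frac1{\ell+1}\sum_x\PP_x\big(X[0,\ell]\cap A\ne\emptyset\big).
\]
The functions $Z$, $\Cp$ and $\Cb$ are monotone and subadditive. Also $\Cp_j(A)\le\Cb(A)\le|A|$ for $j\ge\ell$.

\begin{lem}\label{caps}
For finite sets $A,B$ and all $r,n\ge1$:
\begin{enumerate}
\item[(i)] $\|\Cb\,X[0,n]\|_{L^r}\le C_r(n/s+\ell)$;
\item[(ii)] $\sum_j(1+\mu)^{-j}\,|\Cp_j(A)-\Cp(A)|\le C\big(\ell|A|+\Cb(A)^2\log s\big)$;
\item[(iii)] $\E\big|\Cp A+\Cp B-\Cp(A\cup(B+X_n))\big|\le C\,\Cp A\,\Cp B/n$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Cut the walk into blocks of length $\ell$. The values of $\Cb$ on the blocks are independent and at most $\ell+1$. By \eqref{saus}, they have mean $O(\ell/s)$. Apply Bernstein's inequality.

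(ii) Let $e_A(a)$ be the probability that a walk from $a$ never returns to $A$. Decomposing at the last visit to $A$ gives
\[
\PP_x\big(X[n,\infty)\cap A\ne\emptyset\big)=\sum_{t\ge n}\sum_{a\in A}P_t(a-x)e_A(a)\le C\Cp(A)/n .
\]
For $j\ge2\ell$, the Markov property at time $\lfloor j/2\rfloor$ then gives $0\le\Cp_j(A)-\Cp(A)\le C\Cb(A)^2/j$. For $j<2\ell$, use the bound $|A|$. Now sum over $j$.

(iii) Let $G=\sum_tP_t$. The capacity of a set is the maximum of $2|\nu|-\langle\nu,G\nu\rangle$ over measures $\nu$ on it, where $|\nu|$ is the total mass. Take $\nu=e_A+e_{B+X_n}$. The nonnegative defect in (iii) is then at most $2\langle e_A,Ge_{B+X_n}\rangle$. Finally, $\E G(x+X_n)\le C/n$ for all $x$.
\end{proof}

\begin{lem}\label{lln}
Let $\mathsf C_n=\Cp(\LE X[0,n])$. For each fixed $R$,
\[
\sup_{n\le RT}\E\,\big|\mathsf C_n/\kappa-n/T\big|\longrightarrow0 .
\]
\end{lem}
\begin{proof}
Let $n,n'\le RT$, and consider the path $X[0,n+m+n']$. Apply \eqref{window} to the two independent walks that leave $X_t$ forwards and backwards, for $t=n$ and $t=n+m$. With probability $1-o(1)$, for both values of $t$, the part before $t-m$ avoids the part after $t$, and the part before $t$ avoids the part after $t+m$.

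On this event, the mixed erasure at time $n$ switches direction by time $n+m$. Comparing skeleton times as in Section~\ref{S4}, it differs from
\[
\LE X[0,n]\ \cup\ \RLE X[n+m,n+m+n']
\]
only within $X[n-m,n+2m]$. By Lemma~\ref{caps}(i), that segment has mean capacity $o(\kappa)$, and the exceptional event also contributes $o(\kappa)$ to the mean. The two displayed pieces have independent shapes and are separated by an independent $m$-step displacement. By Lemma~\ref{caps}(iii), their capacities add up to an error $O(\kappa^2/m)=o(\kappa)$ in $L^1$.

Using Lemma~\ref{mixed} and (B), we conclude that $\mathsf C_{n+m+n'}$ can be coupled with a sum of independent copies of $\mathsf C_n$ and $\mathsf C_{n'}$, with $L^1$ error $o(\kappa)$.

Fix $\epsilon>0$ and put $n_\epsilon=\lfloor\epsilon T\rfloor$. By iteration, for $n\le RT$ the variable $\mathsf C_n$ is within $o(\kappa)$ of a sum of $\lfloor n/(n_\epsilon+m)\rfloor$ independent copies of $\mathsf C_{n_\epsilon}$ and one remainder term. Each term has $L^2$ norm $O(\epsilon\kappa)$, by Lemma~\ref{caps}(i). Hence
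\[
\E|\mathsf C_n-\alpha n|\le C_R\sqrt\epsilon\,\kappa+o(\kappa),\qquad\alpha=\E\mathsf C_{n_\epsilon}/(n_\epsilon+m)=O(1/s).
\]
Letting $\epsilon\to0$ slowly, we find $\alpha=\alpha(T)=O(1/s)$ such that $\sup_{n\le RT}\E|\mathsf C_n-\alpha n|=o(\kappa)$ for every $R$.

To identify $\alpha$, note that Wilson's algorithm gives $\chi=\E Z(\LE X[0,\xi])$. By Lemma~\ref{caps}(i) and (ii), this equals $T\,\E\mathsf C_\xi+o(\chi)=\alpha T^2+o(\chi)$. So $\alpha\sim\kappa/T$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{T3}}
Define a Markov chain of sets, starting from $U_0=\LE X[0,\xi]$ with $X_0=0$. Given $U_i=U$, consider all paths $(x_0,\dots,x_j)$ that first meet $U$ at their last point. Give such a path the weight $(1+\mu)^{-j}\prod_tc(x_{t+1}-x_t)$. The total weight is $Z(U)$. Choose a path proportionally to its weight, and add its loop-erasure to $U$ to obtain $U_{i+1}$. Wilson's algorithm and Proposition~\ref{flow}(ii) give
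\begin{equation}\label{moments}
\lim_{N\to\infty}\E|S_0|^r=\E\prod_{i=0}^{r-1}Z(U_i).
\end{equation}

We will use the following domination. For paths of length $j\ge\ell$, drop the requirement that the first $j-\ell$ points avoid $U$. The resulting measure is a product. The last $\ell$ steps carry mass $(1+\mu)^{-j}\Cp_\ell(U)\le(1+\mu)^{-j}\Cb(U)$, and the first $j-\ell$ increments are those of an independent free walk.

\emph{Step 1: convergence in law.} Fix $R$, and suppose that
\[
|U|\le RT,\qquad\kappa/R\le\Cp(U)\le\Cb(U)\le R\kappa .
\]
All estimates in this step are uniform over such $U$. By Lemma~\ref{caps}(ii), $Z(U)=T\Cp(U)+o(\chi)$, and $j/T$ converges in law to an exponential variable of mean one.

Condition on $j$, with $j/T$ in a compact subset of $(0,\infty)$. The law of the path is at most $R^2$ times the normalized product measure. It therefore suffices to prove statements of probability $1-o(1)$ under the product measure.

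Under that measure, $x[0,j-2m]$ avoids $x[j-m,j-\ell]$ with probability $1-o(1)$, by \eqref{window}. It avoids the last $\ell+1$ points with probability $1-O(\ell/m)$, by \eqref{crit}. In that case $\LE x[0,j]$ and $\LE x[0,j-m]$ differ only within $x[j-2m,j]$, whose capacity is $o(\kappa)$ in probability.

By Lemma~\ref{lln}, the set $\LE x[0,j-m]$ has capacity $\kappa j/T+o(\kappa)$ in probability. Its position relative to $U$ includes an independent displacement by $m-\ell$ steps. So Lemma~\ref{caps}(iii) gives
\[
\Cp(U_{i+1})=\Cp(U)+\kappa j/T+o(\kappa)\quad\text{in probability.}
\]
Moreover, $|U_{i+1}|/T$ and $\Cb(U_{i+1})/\kappa$ are tight, by Lemma~\ref{caps}(i).

Lemmas~\ref{caps} and~\ref{lln} give the corresponding statements for $U_0$. By induction,
\[
\big(Z(U_0),\dots,Z(U_{r-1})\big)/\chi\ \Longrightarrow\ (\zeta_1,\dots,\zeta_r),
\]
where $\zeta_1<\zeta_2<\cdots$ are the points of a Poisson process of rate one.

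\emph{Step 2: uniform integrability.} Put $\theta(U)=1+\Cb(U)/\kappa+\ell|U|/\chi$. We claim that for every $a\ge0$,
\begin{equation}\label{ui}
Z(U)\,\E\big[\theta(U_{i+1})^a\mid U_i=U\big]\le C_a\,\chi\,\theta(U)^{a+1}.
\end{equation}
Paths with $j<\ell$ have total weight at most $\ell|U|\le\chi\theta(U)$, and they increase $\theta$ by $O(1)$. For $j\ge\ell$, use the product measure. By Lemma~\ref{caps}(i), the increase of $\theta$ has all its $L^a$ norms of order at most $1+j/T$. Summing over $j$ against $(1+\mu)^{-j}\Cb(U)$ proves \eqref{ui}.

All moments of $\theta(U_0)$ are bounded. Iterating \eqref{ui} therefore gives $\E\prod_{i<r}Z(U_i)\le C_r\chi^r$. Since $Z(U_i)$ increases with $i$,
\[
\E\prod_{i<r}Z(U_i)^2\le\E\prod_{i<2r}Z(U_i)\le C_{2r}\chi^{2r}.
\]
So the normalized products in \eqref{moments} are uniformly integrable.

\emph{Step 3: the limit.} Steps 1 and 2 show that
\[
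\lim_{T\to\infty}\lim_{N\to\infty}\E\big(|S_0|/\chi\big)^r=\E[\zeta_1\cdots\zeta_r]
=\int_0^\infty te^{-t}\,\frac{(t^2/2)^{r-1}}{(r-1)!}\,dt=(2r-1)!! .
\]
These are the moments of the square of a standard Gaussian. By Proposition~\ref{cov}, Lemma~\ref{slow} and \eqref{solved}, we have $\chi\sim T^2/(3I(T))=2S_*$. Twice the square of a standard Gaussian has density $t^{-1/2}e^{-t/4}/(2\sqrt\pi)$, which proves the first assertion.

This law is determined by its moments. Hence $|S_0|/S_*$ converges to it in distribution when $N$ grows fast enough. The expected number of avalanches per site with size in $[aS_*,bS_*]$ equals $\E\big[|S_0|^{-1};\,aS_*\le|S_0|\le bS_*\big]$, and the second assertion follows. \qed

\end{document}
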